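\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\epr}{\hfill$\square$\bigskip}
\newcommand{\rem}{\noindent{\bf Remark}. }
\newcommand{\rems}{\noindent{\bf Remarks}. }
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ue}{\hat e}
\newcommand{\vt}{\vartheta}
\newcommand{\ev}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A sharp threshold for the Higgs mechanism\\ in lattice scalar QED in d=3}
\author{Claude}
\date{Autonomous unpublished manuscript}
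\maketitle

\begin{abstract}
We determine the charges for which noncompact lattice scalar QED in three dimensions has a Higgs phase. Let $e_c^2/4\pi^2$ be the inverse temperature at which the Villain model loses exponential decay. If $e<e_c$, then for every quartic coupling a sufficiently negative scalar mass term gives an infinite volume limit with a mass gap for all local gauge invariant observables. If $e\ge e_c$, no choice of the potential gives a gap. In that case the effective charge at scale $L$ is at least $L^{-o(1)}$, and its geometric mean over scales exceeds a universal constant. For the critical point of the frozen superconductor this proves the inequality $\eta_A\le 1$ in the predicted identity $\eta_A=1$ for the anomalous dimension of the photon. By duality we obtain universal lower bounds on the current fluctuations and winding numbers of the critical Villain and XY models in three dimensions.
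\end{abstract}

\section{Introduction}

\subsection{overview}

This paper is about the infrared behavior of scalar quantum electrodynamics (QED) on a three dimensional lattice, with the noncompact Maxwell action and no bare photon mass. We ask for which values of the charge $e$ the Higgs mechanism can operate in infinite volume. No coupling is assumed to be small. The lattice spacing stays fixed, and the continuum limit is not treated.

The answer is a threshold which does not depend on the quartic coupling. Let $\beta_c$ be the inverse temperature at which the three dimensional Villain model loses exponential decay, and put $e_c=2\pi\sqrt{\beta_c}$. For $e<e_c$ a sufficiently negative mass term produces an infinite volume state in which all local gauge invariant observables cluster exponentially. For $e\ge e_c$ this never happens. Indeed the correlation function of the field strength then has an infinite first moment, so it cannot decay like any power faster than $|x|^{-4}$. This is theorem \ref{main}.

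The second statement comes from a bound on the renormalization group flow. Let $\sigma(L)$ be the variance of the block averaged magnetic flux through a square of side $L$, in units of the flux quantum. Up to a constant it is the square of the effective charge at scale $L$. It grows like $L$ for the free Maxwell field and is $O(L^{-1})$ in the Higgs phase. One writes $\sigma(L)\approx L^{1-\eta_A}$, which corresponds to a photon propagator $|p|^{-2+\eta_A}$. At a continuous superconducting transition the charge is expected to reach a nonzero fixed point, so that $\eta_A=1$ \cite{HT96}, \cite{HS00}. Simulations at $e=e_c$, in the ``frozen'' limit of an infinitely large Higgs field, give $\eta_A=0.98(4)$ \cite{NRR03}.

We prove that for all $e\ge e_c$, the threshold included, $\sigma(L)\ge L^{-o(1)}$ and the geometric mean of $\sigma$ over scales is bounded below by a universal constant. Thus $\eta_A\le1$. For the total flux through a torus we get a universal lower bound at every scale. This is theorem \ref{flow}. The opposite inequality $\eta_A\ge1$ at the critical point is not proved here.

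The ultraviolet problem for this model was studied by Balaban \cite{Bal82} and King \cite{Kin86}. Dimock \cite{Dim15} gave a renormalization of the small field flow which uses no perturbation theory. He ends by pointing to mass generation, exponential decay and the infinite volume limit as goals, following Balaban, Imbrie and Jaffe \cite{BIJ88}. On a fixed lattice these goals were reached at weak coupling by Balaban, Brydges, Imbrie and Jaffe \cite{BBIJ84}; see also Kennedy and King \cite{KK86}. In the other direction Borgs and Nill \cite{BN86}, \cite{BN87} showed that there is no Higgs mechanism in noncompact scalar lattice QED once the charge is large enough.

These results leave an interval of charges undecided. The duality of Peskin \cite{Pes78} and Dasgupta and Halperin \cite{DH81} suggests that the threshold is $e_c$. To prove this one has to work at the critical point of the Villain model, where no expansion is available. We do not need to know that long range order sets in at $\beta_c$.

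There are two new ingredients. The first is lemma \ref{key}. It uses Gauss's law and two successive reflections to bound the \emph{ratio} of the Villain two point function at two scales by the flux fluctuations of the vacuum. Since only a ratio appears, the unknown critical exponent of the spin field drops out. That a power law lower bound controls such ratios at most scales is an observation used by Aizenman and Duminil-Copin \cite{ADC21}. The scalar field is then restored by an inequality of Regev and Stephens-Davidowitz \cite{RS17}, which was applied to the Villain model in \cite{AHPS21}.

The second is lemma \ref{loops}. It expresses the ratio between the partition functions of a doubled torus and of two separate tori as the probability that certain loops do not wind. The loops are those of van Engelenburg and Lis \cite{EL23}. This lets us verify, for every $\beta<\beta_c$, a finite volume criterion for the mass gap which is stable under perturbations. The criterion is due to OpenAI \cite{OAI26} in two dimensions, and the method was extended to higher dimensions by Grover \cite{Gro26}. We include a proof of the version we use. A different kind of control of the whole range $\beta<\beta_c$, analyticity of the free energy, is obtained in \cite{DL26}.

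\subsection{the model}

Let $n=(n_1,n_2,n_3)$ with each $n_i$ even and at least four, and let $|n|=n_1n_2n_3$. The lattice is the torus $\bbT_n=\prod_i\bbZ/n_i\bbZ$, with unit vectors $\ue_i$. There is a complex field $\phi$ on sites and a real field $A$ on oriented bonds. The action is
\be\label{action}
\frac12\|dA\|^2+\frac12\sum_{(x,x')}\big|\exp(ieA(x,x'))\phi(x')-\phi(x)\big|^2+\sum_xV(|\phi(x)|),
\qquad V(\rho)=\frac12\mu\rho^2+\frac14\lambda\rho^4 .
\ee
Here $e>0$, $\lambda>0$ and $\mu\in\bbR$. Each bond and plaquette is counted once. This is the unit lattice action of \cite{Dim15}.

We pass to gauge invariant variables. Write $\phi=\rho\exp(i\theta)$ and $eA+d\theta=B+2\pi k$, with $B\in(-\pi,\pi]$ and $k$ an integer on each bond. The field strength in units of the flux quantum is
\be
F=\frac{e}{2\pi}\,dA=J+\frac{dB}{2\pi},
\ee
where $J=dk$ is an integer valued function on plaquettes with $dJ=0$. Put
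\be
\beta=\frac{e^2}{4\pi^2}.
\ee
The partition function is
\be\label{Z}
Z(n)=\sum_{J:\,dJ=0}\int\exp\Big(-\frac{\|F\|^2}{2\beta}-\frac12\sum_{(x,x')}\big|\exp(iB(x,x'))\rho(x')-\rho(x)\big|^2-\sum_xV(\rho(x))\Big)\prod dB\prod\rho\,d\rho .
\ee
Expectations are denoted $\ev{\cdot}_n$, and $\ev{O;O'}=\ev{OO'}-\ev{O}\ev{O'}$. A \emph{local observable} is a function of finitely many of the variables $\rho,B,J$.

Let $W_i\in\bbZ$ be the sum of $F$ over the plaquettes of a plane $x_i=$ const. It does not depend on the plane. The sum in (\ref{Z}) allows all values of $W=(W_1,W_2,W_3)$, that is all $U(1)$ bundles over the torus. A periodic field $A$ corresponds to the constraint $W=0$. Our infinite volume results hold with either convention.

\begin{defn}\label{gapdef}
The model has \emph{mass gap at least} $m>0$ if the following hold.
\begin{enumerate}
\item On cubic tori of side tending to infinity, the expectations of all bounded local observables converge to those of a probability measure $\ev{\cdot}$.
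\item If $O,O'$ are square integrable local observables supported in $\{x_i\le s\}$ and $\{x_i\ge s+r\}$ with $r\ge0$, then
\be\label{cluster}
|\ev{O;O'}|\le\ev{|O|^2}^{1/2}\ev{|O'|^2}^{1/2}\exp(-mr).
\ee
\end{enumerate}
\end{defn}

A \emph{limit state} is a weak limit of the laws of $F$ along tori whose sides all tend to infinity, with or without the constraint $W=0$. Limit states always exist by lemma \ref{states} below.

\subsection{the frozen model}

As $\mu\to-\infty$ the field $B$ is driven to zero and $F=J$. The resulting model is the \emph{frozen superconductor}. We identify plaquettes with bonds of the dual lattice and write $F_i(z)$ for the value on $(z,z+\ue_i)$. Then $dF=0$ becomes
\be
\dv F(z)\equiv\sum_i\big(F_i(z)-F_i(z-\ue_i)\big)=0 .
\ee

We also need currents with sources. Let $\Gamma$ be a finite graph and $q$ an integer valued function on its sites. Summing over integer currents $J$ on $\Gamma$, define
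\be
Z^q_\Gamma=\sum_{\dv J=q}\exp\Big(-\frac{\|J\|^2}{2\beta}\Big),
\qquad
[f]^q_\Gamma=\frac1{Z^0_\Gamma}\sum_{\dv J=q}f(J)\exp\Big(-\frac{\|J\|^2}{2\beta}\Big).
\ee
The frozen partition function is $Z^0_{\bbT_n}$. Fourier transformation gives
\be\label{villain}
Z^q_\Gamma=\int\exp(-iq\cdot\theta)\prod_{(z,z')}v\big(\theta(z)-\theta(z')\big)\prod_z\frac{d\theta(z)}{2\pi},
\qquad v(\theta)=\sum_{k\in\bbZ}\exp\Big(-\frac{k^2}{2\beta}+ik\theta\Big)>0 .
\ee
This is the Villain model at inverse temperature $\beta$ with free boundary conditions. Its two point function is $G_\Gamma(x,y)=[1]_\Gamma^{\delta_x-\delta_y}\le1$.

The next lemma collects classical correlation inequalities. Sources are given in appendix \ref{app}. Let $\Lambda_r=\{z:|z|_\infty\le r\}$.

\begin{lem}\label{facts}
\begin{enumerate}
\item $G_\Gamma$ is nondecreasing in $\beta$ and in $\Gamma$. If $f$ is local and polynomially bounded and $q$ has finite support, then $[f]^q_\Gamma$ has a limit $[f]^q$ as $\Gamma\uparrow\bbZ^3$, independent of the sequence of graphs. We write $G=G_{\bbZ^3}$ for the limit of $G_\Gamma$, and $g(r)=G(0,r\ue_1)$.
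\item $g$ is nonincreasing and $g(|z|_1)\le G(0,z)\le g(|z|_\infty)$.
\item If $q=\delta_{x_1}-\delta_{x_2}+\delta_{x_3}-\delta_{x_4}$ then
\be\label{gaussian}
[1]^q\le G(x_1,x_2)G(x_3,x_4)+G(x_1,x_4)G(x_3,x_2).
\ee
\item Let $\Gamma$ be $\bbZ^3$ or a torus with all sides at least $2r+2$. If $|x-y|_\infty>r\ge1$ then
\be\label{lieb}
G_\Gamma(x,y)\le\sum_{|z|_\infty=r}G_{\Lambda_r}(0,z)\,G_\Gamma(x+z,y).
\ee
\end{enumerate}
\end{lem}

Now define
\be
m(\beta)=\liminf_{r\to\infty}\Big(-\frac1r\log g(r)\Big),
\qquad\beta_c=\sup\{\beta:m(\beta)>0\},
\qquad e_c=2\pi\sqrt{\beta_c}.
\ee
By monotonicity $m(\beta)>0$ for all $\beta<\beta_c$. We have $\beta_c>0$ by (\ref{lieb}), and $\beta_c<\infty$ since there is long range order for large $\beta$ \cite{FS82}. Numerically $\beta_c\approx0.333$ \cite{NRR03}, so $e_c^2\approx13.1$.

There are at most $26r^2$ points with $|z|_\infty=r$. Hence
\be\label{boundarysum}
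\sum_{|z|_\infty=r}G_{\Lambda_r}(0,z)\le26\,r^2g(r).
\ee
This has the following standard consequence.

\begin{lem}\label{power}
If $\beta\ge\beta_c$ then $g(r)\ge(26r^2)^{-1}$ for all $r\ge1$.
\end{lem}

\pr Otherwise the left side of (\ref{boundarysum}) is less than one for some $r$. It is continuous in $\beta$, so it is still less than one at some $\beta'>\beta$. Iterating (\ref{lieb}) gives $m(\beta')>0$, which contradicts $\beta'>\beta_c$. \epr

\noindent\textbf{Convention}: The constants $c_0,c_1$ are pure numbers. The letter $C$ denotes a constant which may depend on the couplings but not on any length. Its value is not the same in every formula.

\section{Block averages}

\subsection{block flux}

Let $L\ge1$ be an integer and $h_L(s)=\max(1-|s|/L,0)$. For $\{i,j,k\}=\{1,2,3\}$ and $y\in\bbZ^3$ define
\be\label{Phi}
\Phi_{L,i}(y)=\frac1L\sum_{z:\,0\le z_i<L}h_L(z_j)h_L(z_k)\,F_i(y+z).
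\ee
This is the flux through a square of side $L$, averaged over $L^3$ translates. Up to normalization it is the field strength of the block averaged gauge field in \cite{Dim15}. We use the same symbol with $J$ in place of $F$.

The difference $h_L(s)-h_L(s+1)$ equals $1/L$ for $0\le s<L$, equals $-1/L$ for $-L\le s<0$, and is zero otherwise. So summation by parts gives Gauss's law in the form
\be\label{gauss}
\sum_zh_L(z_1)h_L(z_2)h_L(z_3)\,\dv F(y+z)=\sum_i\big(\Phi_{L,i}(y)-\Phi_{L,i}(y-L\ue_i)\big).
\ee

In the frozen model let
\be
S(L)=\big[\Phi_{L,i}(y)^2\big]^0 .
\ee
By lemma \ref{facts} this does not depend on $i$ or $y$.

We have $h_{6L}(s)=\sum_lh_6(l)h_L(s-lL)$ and $\sum_lh_6(l)=6$. Therefore $\Phi_{6L,i}(0)$ is a combination of the $\Phi_{L,i}(y)$ with nonnegative coefficients adding up to $36$. The triangle inequality gives
\be\label{growth}
S(6L)\le6^4S(L).
\ee

\subsection{reflections}

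Let $\vt$ be the reflection in a plane $z_i=s+\frac12$ with $s\in\bbZ$. Let $H_+,H_-$ be the two halves of $\bbZ^3$, in either order, and let $\vt q=q\circ\vt$. The following is a form of reflection positivity \cite{FILS78}.

\begin{lem}\label{reflect}
Let $q_\pm$ have finite support in $H_\pm$. Let $f$ be a local function with $0\le f\le1$ which depends only on bonds with both ends in $H_+$. Then
\be
\big([f]^{q_++q_-}\big)^2\le[f]^{q_+-\vt q_+}\ [1]^{q_--\vt q_-}.
\ee
\end{lem}

\pr Take a large box $\Gamma$ invariant under $\vt$. Let $j$ denote the currents on the bonds which cross the plane, directed from $H_+$ to $H_-$, and let $w(j)=\exp(-\|j\|^2/2\beta)$. Let $U_\pm(j;f,q)$ be the weighted sum of $f$ over those currents in $\Gamma\cap H_\pm$ which together with $j$ have divergence $q$ on $H_\pm$. Then
\be
Z^0_\Gamma\,[f]_\Gamma^{q_++q_-}=\sum_jw(j)\,U_+(j;f,q_+)\,U_-(j;1,q_-).
\ee
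Reflecting a current and reversing its sign leaves $j$ fixed and sends the sources $q$ to $-\vt q$. Hence $U_\pm(j;1,q_\pm)=U_\mp(j;1,-\vt q_\pm)$. Since $0\le f\le 1$ this gives
\be
\begin{split}
U_+(j;f,q_+)^2&\le U_+(j;f,q_+)\,U_-(j;1,-\vt q_+),\\
U_-(j;1,q_-)^2&=U_+(j;1,-\vt q_-)\,U_-(j;1,q_-).
\end{split}
\ee
Apply the Schwarz inequality to the sum over $j$ and let $\Gamma\uparrow\bbZ^3$. \epr

\subsection{lower bounds}

A unit source sends one unit of flux through any surface around it, so some piece of the surface carries a flux of order one. With two reflections we can separate that piece from the source and the sink. What is left is the probability of the same flux in the vacuum.

\begin{lem}\label{key}
Let $c_0=\frac12\,54^{-6}$. For all $\beta>0$ and $L\ge1$
\be
S(L)\ge c_0\left(\frac{g(6L)}{g(L)}\right)^4 .
\ee
\end{lem}

\pr Let $x=(3L,3L,0)$ and suppose $\dv J=\delta_0-\delta_x$. Sum (\ref{gauss}) over $y\in\{-L,0,L\}^3$. On the left the total weight is one at the origin and zero at $x$. On the right the sum telescopes. The result is
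\be\label{fiftyfour}
1=\sum\pm\,\Phi_{L,i}(y).
\ee
There are $54$ terms. In each of them $y_i\in\{L,-2L\}$, and the other two coordinates of $y$ lie in $\{-L,0,L\}$.

For each term let $\chi$ be the indicator function of $|\Phi_{L,i}(y)|\ge1/54$. By (\ref{fiftyfour}) at least one of these equals one. Hence there is a term for which
\be\label{pick}
[\chi]^{\delta_0-\delta_x}\ge\frac{G(0,x)}{54}\ge\frac{g(6L)}{54}.
\ee
Fix this term. The ends $z$ of the bonds on which $\chi$ depends satisfy $|z|_\infty\le2L$. Moreover they all satisfy $z_i\ge L$, or they all satisfy $z_i\le-L$.

Choose $j\in\{1,2\}$ with $j\ne i$, and reflect in the plane $z_j=2L+\frac12$. The origin and the bonds of $\chi$ are on one side and $x$ is on the other. The image of the origin is $x'=(4L+1)\ue_j$. The image of $x$ is at distance $2L-1\ge L$ from $x$. So lemma \ref{reflect} gives
\be\label{first}
\big([\chi]^{\delta_0-\delta_x}\big)^2\le[\chi]^{\delta_0-\delta_{x'}}\,g(L).
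\ee

Since $j\ne i$, both $0$ and $x'$ have $i$-th coordinate zero. They are separated from the bonds of $\chi$ by one of the planes $z_i=\pm(L-\frac12)$. Let $\vt$ be the reflection in that plane, and use lemma \ref{reflect} with $q_+=0$ and $q_-=\delta_0-\delta_{x'}$. The sources $q_--\vt q_-$ alternate in sign around a rectangle with sides $4L+1$ and $2L-1$. By (\ref{gaussian}) and Chebyshev's inequality
\be\label{second}
\big([\chi]^{\delta_0-\delta_{x'}}\big)^2\le[\chi]^0\big(g(4L+1)^2+g(2L-1)^2\big)\le2\cdot54^2\,S(L)\,g(L)^2 .
\ee
Combining (\ref{pick}), (\ref{first}) and (\ref{second}) we get $g(6L)^4\le2\cdot54^6\,S(L)\,g(L)^4$. \epr

\begin{lem}\label{frozenflow}
Let $\beta\ge\beta_c$ and $c_1=936^{-4}c_0$. For all $L,N\ge1$
\be\label{product}
\prod_{k=0}^{N-1}\min\big(1,S(6^kL)\big)\ge c_1^NL^{-8}
\ee
and
\be\label{allscales}
S(L)\ge c_1\exp\big(-12\sqrt{\log L}\,\big).
\ee
\end{lem}

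\pr The lower bound in lemma \ref{key} is at most one, so it is also a lower bound for $\min(1,S(L))$. The product of these bounds telescopes. By lemma \ref{power} and $g(L)\le1$, the left side of (\ref{product}) is at least
\be
c_0^N\,g(6^NL)^4\ge c_0^N\,(26\cdot36^NL^2)^{-4}\ge c_1^NL^{-8}.
\ee
By (\ref{growth}) it is at most $6^{2N(N-1)}S(L)^N$. Therefore
\be
S(L)\ge c_1\,6^{-2(N-1)}L^{-8/N}.
\ee
Choose $N$ with $N-1\le\sqrt{\log L}\le N$, and use $2\log6+8<12$. \epr

\subsection{restoring the scalar field}

The scalar part of the weight in (\ref{Z}) does not involve $J$. This is the only property of the scalar field used in this subsection.

\begin{lem}\label{states}
Limit states exist. Each is translation invariant, has finite second moments, and has $\dv F=0$. If $\gamma$ is an integer current with finite support and $\dv\gamma=0$, then for measurable $f\ge0$
\be\label{shift}
\ev{f(F-\gamma)}=\Big\langle f(F)\exp\Big(-\frac{2(F,\gamma)+\|\gamma\|^2}{2\beta}\Big)\Big\rangle .
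\ee
\end{lem}

\pr On a torus, condition on $\rho$ and $B$. The conditional expectation of $\exp(\|F\|^2/4\beta)$ is
\be
\sum_J\exp\big(-\|F\|^2/4\beta\big)\Big/\sum_J\exp\big(-\|F\|^2/2\beta\big).
\ee
In the numerator drop all constraints on $J$. In the denominator keep only $J=0$, for which $|F|\le2$. This bounds the ratio by $C^{|n|}$. By Jensen's inequality $\ev{\|F\|^2}_n\le C|n|$, and by translation invariance $\ev{F_i(z)^2}_n\le C$. This gives tightness and the finiteness of second moments in the limit. Translation invariance and $\dv F=0$ pass to the limit.

On a large torus (\ref{shift}) is the change of variables $J\to J+\gamma$, which does not alter $W$. The identity passes to the limit when $f$ is a continuous compactly supported function of a finite set of variables containing the support of $\gamma$. Such functions determine the measures on both sides. \epr

We use the following theorem of Regev and Stephens-Davidowitz \cite[corollary 3.2]{RS17}. Let $\cL$ be a lattice in a finite dimensional Euclidean space. Give each coset $\xi+\cL$ the probability measure with weights proportional to $\exp(-\|\cdot\|^2/2\beta)$. Then for every $\xi$ the covariance matrices satisfy
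\be\label{RS}
\mathrm{Cov}(\xi+\cL)\ge\mathrm{Cov}(\cL)
\ee
as quadratic forms. The lattice need not have full rank, since the part of $\xi$ orthogonal to its span is constant on the coset.

\begin{lem}\label{compare}
For all $e,\lambda,\mu$ and every limit state,
\be
\ev{\Phi_{L,i}(0);\Phi_{L,i}(0)}\ge S(L),
\ee
where $S(L)$ is taken at $\beta=e^2/4\pi^2$.
\end{lem}

\pr Let $\Gamma$ be a box containing the bonds in $\Phi_{L,i}(0)$. Let $\cL$ be the lattice of integer currents in $\Gamma$ with no divergence. Choose a measurable fundamental domain for translation by $\cL$, and write $F=\xi+\gamma$ with $\xi$ in this domain and $\gamma\in\cL$. Apply (\ref{shift}) to functions supported in the domain. This shows that, given $\xi$, the probability of $\gamma$ is proportional to $\exp(-\|\xi+\gamma\|_\Gamma^2/2\beta)$.

By (\ref{RS}) the conditional variance of $\Phi_{L,i}(0)$ is at least $[\Phi_{L,i}(0)^2]^0_\Gamma$. Hence so is the variance. Now let $\Gamma\uparrow\bbZ^3$. \epr

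\subsection{upper bounds}

For a limit state define
\be
\sigma(L)=\ev{\Phi_{L,1}(0);\Phi_{L,1}(0)},\qquad D_{ij}(z)=\ev{F_i(0);F_j(z)} .
\ee

\begin{lem}\label{upper}
If $\sum_{i,j,z}|z|\,|D_{ij}(z)|<\infty$ then $\sigma(L)\to0$ as $L\to\infty$. If $\sum_{i,j,z}|z|^2|D_{ij}(z)|<\infty$ then $\sigma(L)\le C/L$.
\end{lem}

\pr The matrix $\hat D(p)=\sum_zD(z)\exp(-ip\cdot z)$ is nonnegative. It is of class $C^1$ in the first case and $C^2$ in the second. Since $\dv F=0$, it annihilates the vector $\zeta(p)$ with components $1-\exp(-ip_j)$. Letting $p\to0$ along each axis shows that $\hat D(0)=0$. So $\tau(p)=\Tr\hat D(p)\ge0$ has a zero minimum at the origin. Hence $\tau(p)=o(|p|)$ in the first case and $\tau(p)=O(|p|^2)$ in the second.

The matrix $\hat D(p)$ is bounded by $\tau(p)$ times the projection orthogonal to $\zeta(p)$. Thus on $[-\pi,\pi]^3$
\be
\hat D_{11}(p)\le C\,\tau(p)\,\frac{p_2^2+p_3^2}{|p|^2}.
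\ee
The Fourier transform of the weight in (\ref{Phi}) is bounded by
\be
CL^2(1+L|p_1|)^{-1}(1+L|p_2|)^{-2}(1+L|p_3|)^{-2}.
\ee
Putting $p=k/L$ we find
\be
\sigma(L)\le C\int_{|k|_\infty\le\pi L}L\,\tau(k/L)\,\frac{k_2^2+k_3^2}{|k|^2}\,\frac{dk}{(1+|k_1|)^2(1+|k_2|)^4(1+|k_3|)^4}.
\ee
In the first case $L\tau(k/L)\le C|k|$ and $L\tau(k/L)\to0$, so dominated convergence applies. In the second case $L\tau(k/L)\le C|k|^2/L$, and the remaining integral converges. \epr

\section{Transfer operators}

This section adapts the argument of \cite{OAI26}; see also \cite{Gro26}. It applies equally to scalar QED, to the frozen model, and to the spin form (\ref{villain}) of the Villain model. Definition \ref{gapdef} makes sense for all three.

\subsection{doubling defects}

Fix a direction $i$ and the two other sides of the torus. Let $s,s'$ be the values of all variables on the sites, bonds and plaquettes of two adjacent planes $x_i=$ const. Take the weight of the layer bounded by these planes, with the terms of the action lying in the planes multiplied by $\frac12$. Integrate over the variables strictly between the planes, imposing $dJ=0$ on the cubes of the layer when $J$ is present. Call the result $T(s,s')$.

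The kernel $T$ is nonnegative. It is symmetric because the weight is invariant under reflection in the middle plane. It is square integrable because $\int T^2$ is the partition function with $n_i=2$, which is finite. We have $Z(n)=\Tr T^{n_i}$.

Let $t_0\ge t_1\ge\dots$ be the absolute values of the eigenvalues of $T$, with multiplicity. Since the kernel is nonnegative, $t_0$ is an eigenvalue with a normalized eigenfunction $\Omega\ge0$. Define
\be
u(\ell)=\sum_{k\ge1}(t_k/t_0)^\ell .
\ee

Let $n^{(i)}$ be $n$ with $n_i$ doubled. The \emph{doubling defect} is
\be\label{defect}
\Delta_i(n)=2\log Z(n)-\log Z(n^{(i)})=\log\frac{(1+u(n_i))^2}{1+u(2n_i)} .
\ee
It does not change if $Z(n)$ is multiplied by a factor $C^{|n|}$.

We have $u(2\ell)\le u(\ell)$ and $u(2\ell)\le u(\ell)^2$. Hence $\log(1+u(n_i))\le\Delta_i(n)\le2u(n_i)$. If $\Delta_i(n)\le1$ it follows that
\be\label{square}
u(n_i)\le2\Delta_i(n),\qquad\Delta_i(n^{(i)})\le2u(n_i)^2\le8\Delta_i(n)^2 .
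\ee
Doubling two different sides in either order gives $2\Delta_j(n)+\Delta_k(n^{(j)})=2\Delta_k(n)+\Delta_j(n^{(k)})$. Since defects are nonnegative,
\be\label{commute}
\Delta_k(n^{(j)})\le2\Delta_k(n)+\Delta_j(n^{(k)}),\qquad j\ne k .
\ee

\subsection{a criterion for the gap}

For even $L\ge4$ let
\be
a(L)=\max\big\{\Delta_i(n):\ n\in\{L,2L\}^3,\ 1\le i\le 3,\ n_i=L\big\}.
\ee

\begin{lem}\label{criterion}
Suppose $648\,a(L)\le\exp(-mL)$ for some even $L\ge4$ and some $m>0$. Then the model has mass gap at least $m$. In scalar QED and in the frozen model, the probability that $W\ne0$ on a cubic torus is exponentially small in the side.
\end{lem}

\pr (1.) We first show that $a(L)\le1/648$ implies
\be\label{recursion}
a(2L)\le648\,a(L)^2 .
\ee
Regard the shapes $n\in\{L,2L,4L\}^3$ as the vertices of a grid, with $\Delta_j(n)$ attached to the edge from $n$ to $n^{(j)}$. Suppose all defects on a subgrid $I_1\times I_2\times I_3$ are at most $b\le\frac18$, and that $I_j=\{L,2L\}$. Add $4L$ to $I_j$. The new edges in direction $j$ have defect at most $8b^2\le b$ by (\ref{square}). The other new edges then have defect at most $3b$ by (\ref{commute}).

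Given $i$, start with $\{L,2L\}^3$ and extend in the two directions other than $i$. All defects so far are at most $9a(L)$. By (\ref{square}) every edge from $n_i=2L$ to $n_i=4L$ has defect at most $8(9a(L))^2$. This is (\ref{recursion}). By induction
\be\label{dyadic}
648\,a(\ell)\le\exp(-m\ell),\qquad\ell=2^kL,\quad k\ge0 .
\ee

\noindent(2.) Next we allow general sides. Let $\psi(n)=|n|^{-1}\log Z(n)$. This is nonincreasing in each $n_i$, because $(\sum_kt_k^{n_i})^{1/n_i}$ is. Also
\be
\Delta_i(n)=2|n|\big(\psi(n)-\psi(n^{(i)})\big).
\ee
Let $\ell$ be as in (\ref{dyadic}). Nine doublings lead from $(\ell,\ell,\ell)$ to $(8\ell,8\ell,8\ell)$, so
\be
\psi(\ell,\ell,\ell)-\psi(8\ell,8\ell,8\ell)\le\frac{9\exp(-m\ell)}{1296\,\ell^3}.
\ee
Suppose $n_i=\ell$ and the other two sides lie in $[\ell,8\ell]$. Then $2|n|\le128\ell^3$, and monotonicity of $\psi$ gives $\Delta_i(n)\le\exp(-m\ell)$. By (\ref{square}), for all these cross sections,
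\be\label{tail}
u(\ell)\le2\exp(-m\ell),\qquad t_1/t_0\le2^{1/\ell}\exp(-m).
\ee

\noindent(3.) Now we prove convergence. Normalize $T$ so that $t_0=1$. Let $O$ be supported in a cube of even side $R\le\ell$, with $|O|\le1$. Let $T_O$ be the kernel of $T^R$ with $O$ inserted. Then $|T_O|\le T^R$ pointwise, and so $\|T_O\|\le1$. Put $\omega(O)=(\Omega,T_O\Omega)$, which does not depend on $n_i$. If all sides lie in $[2\ell,8\ell]$, an expansion in eigenfunctions gives
\be\label{cylinder}
|\ev{O}_n-\omega(O)|=\left|\frac{\Tr(T_OT^{n_i-R})}{\Tr T^{n_i}}-\omega(O)\right|\le2u(\ell)\le4\exp(-m\ell).
\ee
Changing one side at a time, we see that $\ev{O}_n$ varies by at most $24\exp(-m\ell)$ over this range of shapes. The ranges for $\ell$ and $2\ell$ overlap, and the errors are summable over dyadic $\ell$. Hence on cubic tori every local marginal converges in total variation. The limits define a probability measure $\ev{\cdot}$.

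\medskip
\noindent(4.) For the clustering, first let $O,O'$ be bounded, and take the cross section $(2\ell,2\ell)$. Then
\be
|\omega(OO')-\omega(O)\omega(O')|\le(t_1/t_0)^r\,\|T_O^*\Omega\|\,\|T_{O'}\Omega\| .
\ee
The Schwarz inequality for the kernel gives $|T_{O'}\Omega|^2\le\Omega\cdot T_{|O'|^2}\Omega$ pointwise. Hence $\|T_{O'}\Omega\|^2\le\omega(|O'|^2)$, and likewise $\|T_O^*\Omega\|^2\le\omega(|O|^2)$. Let $\ell\to\infty$ and use (\ref{tail}) and (\ref{cylinder}). This proves (\ref{cluster}) for bounded observables. The general case follows by truncation.

\medskip
\noindent(5.) Finally, $W_i$ is a function of the variables in one plane and is conserved by $T$. For large $\ell$ the top eigenvalue is simple by (\ref{tail}), so $\Omega$ is supported on a single value of $W_i$. The symmetry $(B,J)\to(-B,-J)$ forces this value to be zero. Thus for sides in $[2\ell,8\ell]$ the probability that $W_i\ne0$ is at most $u(n_i)\le2\exp(-m\ell)$. \epr

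\section{Loops}

We now estimate the defects of the Villain model. The number $W_i$ is the total current through a plane, that is the winding number. Let $P_n$ be the probability measure of the frozen model on $\bbT_n$.

\begin{lem}\label{loops}
For the Villain model at any $\beta>0$,
\be\label{wind}
1-\exp(-\Delta_i(n))\le4\,P_n(W_i\ne0)
\ee
and
\be\label{twopoint}
1-\exp(-\Delta_i(n))\le2\sum_{x:\,x_i=0}\ \sum_{y:\,y_i=n_i/2}G_{\bbT_n}(x,y)^2 .
\ee
\end{lem}

\pr Replace each bond of the torus by a path of $N$ bonds. On the new graph consider the plane rotator with bond weight $\exp(K\cos(\theta(z)-\theta(z')))$, where $K=N\beta$. We prove both inequalities for this model, with $x,y$ ranging over sites of the original torus. The lemma follows as $N\to\infty$ by appendix \ref{app}. In this proof $Z^q$ and $G$ refer to the rotator on the subdivided torus $\bbT_n$.

\medskip
\noindent(1.) \emph{Two copies.} Let $M$ be a multigraph with $M_b$ labelled copies of each bond $b$, and let $w(M)=\prod_b(K/2)^{M_b}/M_b!$. Let $\cN_q(M)$ be the number of orientations of $M$ for which outdegree minus indegree equals $q$. Expanding the exponentials gives
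\be
Z^q=\sum_Mw(M)\,\cN_q(M).
\ee
A product $Z^qZ^{q'}$ is then a sum, with weight $w(M)$, over multigraphs whose edges are oriented and colored red or blue. The red edges have divergence $q$ and the blue edges have divergence $q'$. Let $X$ be the orientation, and let $Y$ be $X$ with the blue edges reversed. The pair $(X,Y)$ determines the colors, so
\be\label{twocopies}
Z^qZ^{q'}=\sum_Mw(M)\,\cN_{q+q'}(M)\,\cN_{q-q'}(M).
\ee

For $q=q'=0$ this defines a probability measure on $(M,X,Y)$. Given $M$, the orientations $X,Y$ are independent and uniform among those with no divergence. At each site now pair the edges entering in $Y$ with the edges leaving in $Y$, uniformly and independently. The pairing $\pi$ cuts $M$ into loops. Let $\bP,\bE$ refer to the resulting measure on $(M,X,Y,\pi)$.

If the site $z$ has degree $2d_z$, each $Y$ is compatible with exactly $\prod_zd_z!$ pairings. So given $M$ and $\pi$, the loops are oriented independently and uniformly. Given $M$, the probability of $\pi$ is proportional to $2^{|\pi|}$, where $|\pi|$ is the number of loops.

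\medskip
\noindent(2.) \emph{The double cover.} Choose one bond in each path joining the planes $z_i=0$ and $z_i=1$, and call the set of these bonds the seam. The torus with side $2n_i$ consists of two sheets over $\bbT_n$ which are exchanged across the seam. Let $\tilde Z$ be its partition function. Expand it as before and project the multigraph to $\bbT_n$.

Give each half edge a sign $X=\pm1$, according to whether it leaves or enters its site. Let $Y=X$ if the half edge lies on the first sheet and $Y=-X$ if it lies on the second. The divergence vanishes on both sheets if and only if $X$ and $Y$ each sum to zero at every site. The signs $X$ form an orientation of $M$. The signs $Y$ are opposite at the two ends of an ordinary edge and equal at the two ends of a seam edge. If $\tilde\cN(M)$ is the number of such $Y$, then
\be
\tilde Z=\sum_Mw(M)\,\cN_0(M)\,\tilde\cN(M).
\ee

Each such $Y$ is again compatible with $\prod_zd_z!$ pairings of positive with negative half edges. Conversely, fix a pairing. A loop can be given compatible signs in two ways if it crosses the seam an even number of times, and in no way otherwise. Call a loop of the second kind \emph{odd}. Then
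\be
\cN_0(M)\prod_zd_z!=\sum_\pi2^{|\pi|},\qquad
\tilde\cN(M)\prod_zd_z!=\sum_{\pi\text{ with no odd loop}}2^{|\pi|}.
\ee
Together with (\ref{twocopies}) this gives the identity
\be\label{identity}
\exp(-\Delta_i(n))=\frac{\tilde Z}{(Z^0)^2}=\bP(\text{no loop is odd}).
\ee

\noindent(3.) \emph{Proof of (\ref{wind}).} An odd loop has nonzero winding number in direction $i$. If there is such a loop, then for any orientation of the other loops at least one of its two orientations gives $W_i(Y)\ne0$. Also $W_i(Y)$ is the difference of the winding numbers of the red and blue currents. Hence
\be
\bP(\text{some loop is odd})\le2\,\bP(W_i(Y)\ne0)\le4\,\bP(W_i(\text{red})\ne0).
\ee

\noindent(4.) \emph{Proof of (\ref{twopoint}).} An odd loop passes through an original site $x$ with $x_i=0$ and an original site $y$ with $y_i=n_i/2$. So it suffices to show
\be\label{same}
\bP(\text{some loop visits both $x$ and $y$})\le2\,G(x,y)^2 .
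\ee
This is the path reversal argument of \cite{EL23}, which we recall.

Forget the pairing at $x$ and $y$. The remaining pairing $\pi'$ cuts $M$ into $2k$ paths joining $x$ to $y$ and $l$ pieces which return to their starting points. There are $2^l\binom{2k}{k}$ compatible orientations with no divergence. There are $2^l\binom{2k}{k+1}$ with divergence $2(\delta_x-\delta_y)$. An orientation of either kind is compatible with $\prod_{z\ne x,y}d_z!$ choices of $\pi'$.

The ratio of the two binomial coefficients is $k/(k+1)$. So (\ref{twocopies}) with $q=-q'=\delta_x-\delta_y$ gives
\be
G(x,y)^2=\bE\left(\frac{\cN_{2q}(M)}{\cN_0(M)}\right)=\bE\left(\frac k{k+1}\right)\ge\frac12\,\bP(k\ge1).
\ee
If a loop visits both $x$ and $y$ then $k\ge1$. This proves (\ref{same}). \epr

\rem The left side of (\ref{identity}) involves the whole spectrum of the transfer operator, neutral states included. The right side can be estimated by charged quantities alone. Related counts of orientations of double covers appear in \cite{CI20}.

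\section{The main theorem}

\subsection{the theorem}

\begin{thm}\label{main}
Let $\lambda>0$ be arbitrary.
\begin{enumerate}
\item Let $e<e_c$ and $0<m<m(e^2/4\pi^2)$. There is $\mu_0=\mu_0(e,\lambda,m)$ such that for all $\mu\le\mu_0$ scalar QED has mass gap at least $m$. The probability of a nonzero total flux through a cubic torus is exponentially small in its side, and the same infinite volume state is obtained with periodic $A$.
\item Let $e\ge e_c$. Then for every $\mu\in\bbR$ and every limit state
\be\label{moment}
\sum_{i,j}\sum_{z\in\bbZ^3}|z|\,\big|\ev{F_i(0);F_j(z)}\big|=\infty .
\ee
\end{enumerate}
In particular the model has a mass gap for some value of $\mu$ if and only if $e<e_c$.
\end{thm}

\rems
\begin{enumerate}
\item If $\eta_A=1$, the field strength correlation at a critical point decays like $|z|^{-4}$. Then the power of $|z|$ in (\ref{moment}) cannot be lowered there.
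\item The proof of part 2 only uses that the matter contributes a translation invariant nonnegative weight which depends on $A$ through $\exp(ieA)$. So for $e\ge e_c$ the photon cannot be given a mass by any number of scalar fields whose charges are integer multiples of $e$, whatever their potential.
\item The mass $m(\beta)$ belongs to the Villain spin, which is dual to the vortex of the gauge theory. Local observables carry no vortex number, so they may cluster faster than stated.
\end{enumerate}

\subsection{proof of the theorem}

\subsubsection{freezing}

\begin{lem}\label{freeze}
Fix $e,\lambda,n$. As $\mu\to-\infty$ the defect $\Delta_i(n)$ of scalar QED converges to that of the Villain model at $\beta=e^2/4\pi^2$.
\end{lem}

\pr Let $\rho_0=(-\mu/\lambda)^{1/2}$. After adding a constant to $V$ we have, for $\rho\ge0$,
\be
V(\rho)=\frac14\lambda(\rho^2-\rho_0^2)^2\ge\frac14\lambda\rho_0^2(\rho-\rho_0)^2 .
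\ee
Let $\nu$ be the probability measure proportional to $\rho\exp(-V(\rho))d\rho$. On $(-\pi,\pi]$ define
\be
d\kappa_{\rho,\rho'}(B)=\frac{\rho_0}{\sqrt{2\pi}}\exp\Big(-\frac12(\rho-\rho')^2-\rho\rho'(1-\cos B)\Big)dB .
\ee
Up to a factor $C^{|n|}$, the partition function (\ref{Z}) equals
\be\label{normalized}
\int\prod_xd\nu(\rho(x))\int\prod_{(x,x')}d\kappa_{\rho(x),\rho(x')}(B(x,x'))\ \Theta(B),
\ee
where
\be
\Theta(B)=\sum_{J:\,dJ=0}\exp\Big(-\frac{\|J+dB/2\pi\|^2}{2\beta}\Big).
\ee
The function $\Theta$ is bounded and continuous, and $\Theta(0)=Z^0_{\bbT_n}$.

The $\nu$ measure of the set $|\rho-\rho_0|>\rho_0^{-1/2}$ decays faster than any power of $\rho_0$. The inner integral in (\ref{normalized}) is bounded by a power of $\rho_0$. So we may restrict to $|\rho(x)-\rho_0|\le\rho_0^{-1/2}$ for all $x$. There $\kappa_{\rho,\rho'}$ converges weakly to the unit mass at $B=0$, uniformly in $\rho,\rho'$. Hence (\ref{normalized}) converges to $\Theta(0)$. The factor $C^{|n|}$ cancels in (\ref{defect}). \epr

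\subsubsection{completion of the proof}

Let $e<e_c$, so that $\beta<\beta_c$, and choose $m'$ with $m<m'<m(\beta)$. Let $n\in\{L,2L\}^3$ with $n_i=L$, and put $r=L/2-1$. For $x_i=0$ and $y_i=L/2$, the bounds (\ref{lieb}) and (\ref{boundarysum}) give $G_{\bbT_n}(x,y)\le26r^2g(r)$. There are at most $16L^4$ such pairs. So for large $L$, (\ref{twopoint}) yields
\be
1-\exp(-\Delta_i(n))\le CL^8g(r)^2\le CL^8\exp(-m'L).
\ee
We can therefore fix $L$ so that in the Villain model
\be\label{strict}
648\,a(L)<\exp(-mL).
\ee
This is a strict inequality involving finitely many tori. By lemma \ref{freeze} it also holds in scalar QED for all sufficiently negative $\mu$.

Lemma \ref{criterion} now gives the mass gap and the bound on the total flux. Since the probability of $W=0$ tends to one, conditioning on this event does not change the limit. This proves part 1.

Let $e\ge e_c$. By lemma \ref{compare} and (\ref{product}) with $L=1$, every limit state has
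\be
\limsup_{k\to\infty}\sigma(6^k)\ge c_1>0 .
\ee
By lemma \ref{upper} the sum in (\ref{moment}) must diverge. This proves part 2.

Finally, $F$ is square integrable by lemma \ref{states}. So a mass gap would make the sum in (\ref{moment}) converge, and there is no gap for $e\ge e_c$. \epr

\section{The flow}

We now collect the information on the effective charge. In the ultraviolet regime of \cite{Dim15} the squared charge is small and is multiplied by the block size at each step. The next theorem describes the other end of the flow. Below $e_c$ the scalar field can drive the effective charge to zero. At and above $e_c$ it cannot.

\begin{thm}\label{flow}
Let $\lambda>0$, and let $c_1$ be the constant of lemma \ref{frozenflow}.
\begin{enumerate}
\item If $e<e_c$ and $\mu\le\mu_0$, then $\sigma(L)\le C/L$.
\item If $e\ge e_c$, then for every $\mu$, every limit state, and all $L,N\ge1$
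\be\label{flowbounds}
\sigma(L)\ge c_1\exp\big(-12\sqrt{\log L}\,\big),\qquad
\prod_{k=0}^{N-1}\min\big(1,\sigma(6^k)\big)\ge c_1^N .
\ee
\item If $e\ge e_c$, then for every even $L\ge4$ there are $n\in\{L,2L\}^3$ and a direction $i$ with $n_i=L$ such that for every $\mu$
\be\label{jump}
\ev{W_i^2}_n\ge\frac1{2600}.
\ee
\end{enumerate}
The same statements hold in the frozen model, with part 1 valid for every $e<e_c$.
\end{thm}

\pr Part 1 follows from theorem \ref{main} and lemma \ref{upper}. In the frozen model the gap comes directly from (\ref{strict}) and lemma \ref{criterion}. Part 2 follows from lemmas \ref{frozenflow} and \ref{compare}. Lemmas \ref{states}, \ref{compare} and \ref{upper} apply to the frozen model by setting $B=0$.

For part 3, consider the Villain model at $\beta\ge\beta_c$ and suppose $a(L)<1/648$. Then lemma \ref{criterion} applies to its spin form with some $m>0$. The spin $\exp(i\theta(z))$ has mean zero, so the periodic two point function at $r\ue_1$ is at most $\exp(-mr)$ in the limit. By lemma \ref{facts} the same is true of $g(r)$. This contradicts lemma \ref{power}.

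Hence $\Delta_i(n)\ge1/648$ for one of the pairs $n,i$ in the definition of $a(L)$. By (\ref{wind})
\be
P_n(W_i\ne0)\ge\frac14\big(1-\exp(-1/648)\big)\ge\frac1{2600}.
\ee
Since $W_i$ is an integer with mean zero, its variance in the frozen model is at least $1/2600$.

In scalar QED, condition on $\rho$ and $B$. Then $F$ has the Gaussian distribution on a coset of the lattice of divergence free integer currents on the torus, and $W_i$ is a linear function of $F$. So (\ref{RS}) gives (\ref{jump}). \epr

\rems
\begin{enumerate}
\item If $\sigma(L)=L^{1-\eta_A+o(1)}$ at some $e\ge e_c$, then $\eta_A\le1$. This applies in particular at the critical point of the frozen superconductor. The second bound in (\ref{flowbounds}) says more. For $0<\delta<1$, the fraction of the scales $6^k$, $k<N$, with $\sigma(6^k)<\delta$ is at most $\log c_1/\log\delta$.

\item In the Villain model $S(L)$ measures the dimensionless conductivity at scale $L$. Fisher, Grinstein and Girvin \cite{FGG90} predicted a finite nonzero value at the superconductor-insulator transition. Lemma \ref{frozenflow} shows that it does not tend to zero.

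\item The helicity modulus of the Villain model on $\bbT_n$ is $n_i^2\ev{W_i^2}_n/|n|$. So (\ref{jump}) bounds it below by a universal multiple of $1/L$ for all $\beta\ge\beta_c$. This is a three dimensional counterpart of the planar jump of Nelson and Kosterlitz \cite{NK77}, and of the dichotomy for planar height functions in \cite{Lam22}. We have not tried to optimize the constant.

\item The proofs of lemmas \ref{key} and \ref{frozenflow} and of the bound on $P_n(W_i\ne0)$ do not use the Gaussian form of the weights. They hold word for word for the XY model on $\bbZ^3$, whose currents have Bessel weights, at and below its own critical temperature.
\end{enumerate}

Several questions are left open. The main one is an upper bound $\sigma(L)\le L^{o(1)}$ at the critical point of the frozen model, which would complete the proof of $\eta_A=1$. By lemma \ref{key}, a bound $g(6L)\ge cg(L)$ at every scale would remove the factor $\exp(-12\sqrt{\log L})$ from (\ref{flowbounds}). We have not shown that $\sigma(L)$ grows like $L$ for every $e>e_c$, as it should in a Coulomb phase. Nor have we located the boundary of the Higgs phase in $\mu$ for a given $e<e_c$. The criterion in lemma \ref{criterion} does not refer to the lattice spacing, so an estimate of the defect in a fixed physical volume, uniform in the spacing, would give a gap which survives the continuum limit considered in \cite{Dim15}. No such estimate is attempted here.

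\begin{appendix}

\section{the Villain model as a limit of rotators}\label{app}

The following approximation is standard; see for example \cite{AHPS21}. Replace each bond of a finite graph by a path of $N$ bonds, and consider the plane rotator with coupling $N\beta$. With sources only at original sites, the current is constant along each path. After division by a constant, a current $k$ on a path has weight
\be
w_N(k)=\left(\frac{I_k(N\beta)}{I_0(N\beta)}\right)^N ,
\ee
where $I_k$ is the modified Bessel function. Since $I_k(s)/I_0(s)=1-k^2/2s+O(s^{-2})$, we have $w_N(k)\to\exp(-k^2/2\beta)$ for each $k$.

The convergence also holds in $\ell^1(\bbZ)$. Let $r_k=I_{k+1}(s)/I_k(s)$ for $k\ge0$. The recurrence $I_{k-1}-I_{k+1}=2kI_k/s$ and Tur\'an's inequality $I_{k-1}I_{k+1}\le I_k^2$ give $r_k^{-1}-r_k\ge2k/s$. Hence $r_k\le(1+k/s)^{-1}$, and
\be
\frac{w_N(k+1)}{w_N(k)}\le\Big(1+\frac k{N\beta}\Big)^{-N}\le\Big(1+\frac k\beta\Big)^{-1}.
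\ee
This gives a summable bound independent of $N$. So on a finite graph the normalized partition functions, the spin correlations and the law of the current converge to those of the Villain model.

It is therefore enough to know the inequalities of lemma \ref{facts} for plane rotators on finite graphs.

\medskip
\noindent(1.) By Ginibre's inequality \cite{Gin70}, each $\ev{\cos(q\cdot\theta)}$ is nondecreasing in every coupling. This gives the monotonicity. It also shows that the Villain spin measures converge weakly as $\Gamma\uparrow\bbZ^3$, to a limit independent of the sequence. If $f$ depends on the currents in a finite set of bonds, then $[f]^q_\Gamma$ is the spin expectation of
\be
\exp(-iq\cdot\theta)\sum_Jf(J)\prod_{(z,z')}\frac{\exp\big(-J(z,z')^2/2\beta+iJ(z,z')(\theta(z)-\theta(z'))\big)}{v(\theta(z)-\theta(z'))},
\ee
with the sum and product restricted to that set. This is a continuous local function, so its expectation converges.

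\medskip
\noindent(2.) Suppose a graph is symmetric under a reflection $\vt$, and $x,y$ lie on the same side of the mirror. The inequality of Messager and Miracle-Sol\'e \cite{MM77} states that $G(x,y)\ge G(x,\vt y)$; see \cite{EL23} for a proof for rotators. For even $N$ the mirrors $z_i\in\frac12\bbZ$ and $z_i\pm z_j\in\bbZ$ separate the subdivided lattice along sites. The first family shows that $G(0,z)$ decreases in each $|z_i|$, which gives the upper bound. The second family gives the lower bound.

\medskip
\noindent(3.) Write $\alpha_k=\cos\theta(x_k)$ and $\alpha'_k=\sin\theta(x_k)$. The two components of a rotator are negatively correlated \cite{Dun76}, \cite{KPV76}:
\be
\ev{\alpha_1\alpha_2\alpha'_3\alpha'_4}\le\ev{\alpha_1\alpha_2}\ev{\alpha'_3\alpha'_4}=\tfrac14G(x_1,x_2)G(x_3,x_4).
\ee
By rotation invariance $[1]^q=4\ev{\alpha_1\alpha_2\alpha'_3\alpha'_4}+4\ev{\alpha_1\alpha_4\alpha'_2\alpha'_3}$. This gives (\ref{gaussian}).

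\medskip
\noindent(4.) Inequality (\ref{lieb}) is the inequality of Lieb and Rivasseau \cite{Lie80}, \cite{Riv80}. It is applied to the subdivided cube $x+\Lambda_r$, which meets the rest of the graph only at the original sites $x+z$ with $|z|_\infty=r$.

\end{appendix}

\end{document}
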